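\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\def\GL{\mathrm{GL}}
\def\SL{\mathrm{SL}}
\def\Ad{\mathrm{Ad}}
\def\Lie{\mathrm{Lie}}
\def\ev{\mathrm{ev}}
\def\wt{\mathrm{wt}}
\def\Rad{\mathrm{Rad}}
\def\la{\lambda}
\def\ve{\varepsilon}
\def\g{\mathfrak g}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\F{\mathcal F}
\def\bB{\mathbf B}
\def\bN{\mathbf N}
\def\bU{\mathbf U}
\def\bV{\mathbf V}
\def\bW{\mathbf W}

\begin{document}

\title[Measure classification in positive characteristic]{Ratner's measure classification theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a probability measure on $G/\Gamma$ which is invariant and ergodic under a split unipotent group is homogeneous. Here $G$ is a product of linear algebraic groups over local fields of characteristic $p>0$, and $\Gamma$ is an arbitrary discrete subgroup. No assumption is made on $p$.
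\end{abstract}

\maketitle

\section{Introduction}

Ratner's theorem \cite{R1,R2}, of which Margulis and Tomanov \cite{MT} gave another proof, states that ergodic probability measures for unipotent flows over local fields of characteristic zero are homogeneous. In this paper we prove the same statement in positive characteristic.

The known proofs enlarge the stabilizer of the measure step by step, using the polynomial divergence of nearby orbits. Over a field $k$ of characteristic $p$, the group obtained at each step is algebraic only over a subfield $k^q$. The integer $q$ may grow and the gain in dimension may tend to zero, so the process need not stop. This obstacle is discussed in \cite{EM,MS}.

Earlier results avoid it by restricting the acting group. Mohammadi \cite{M} treated horospherical subgroups, Einsiedler and Mohammadi \cite{EM} classified joinings for maximal horospherical subgroups, and Einsiedler and Ghosh \cite{EG} treated semisimple groups in large characteristic. The closest result is that of Mohammadi and Salehi Golsefidy \cite{MS}. They allow any $p$ and any discrete subgroup. They take $U$ to be horospherical in a semisimple group, and they assume that the measure is also invariant under a split torus expanding $U$. That torus keeps $q$ bounded. Most of our work goes into constructing such a torus.

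An example to keep in mind is $G=\SL_d(\mathbb F_p((t)))$, with $\Gamma$ any discrete subgroup and $U$ the group of upper unipotent matrices in a copy of $\SL_2(\mathbb F_p((t^p)))$ in $G$. The group $\Gamma$ may be infinitely generated and may contain infinite $p$-groups.

Let $\mathcal T$ be a finite set. For $v\in\mathcal T$ let $k_v$ be a local field of characteristic $p$ and $\mathbb G_v$ a linear algebraic $k_v$-group. Put $G=\prod_v\mathbb G_v(k_v)$, and let $\Gamma\subset G$ be a discrete subgroup. For each $v$ let $k'_v\subset k_v$ be an infinite closed subfield, $\mathbb U_v$ a split unipotent $k'_v$-group (possibly trivial), and $\iota_v:\mathbb U_v\to\mathcal R_{k_v/k_v'}(\mathbb G_v)$ a $k'_v$-homomorphism into the Weil restriction. Put
\[
\widetilde U=\prod_v\mathbb U_v(k'_v),\qquad \iota=(\iota_v)_v,\qquad U=\iota(\widetilde U).
\]
A probability measure on $G/\Gamma$ is {\em homogeneous} if it is carried by one closed orbit of its stabilizer.

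\begin{thm}[Unipotent case]\label{t:main}
Every $U$-invariant and $U$-ergodic Borel probability measure on $G/\Gamma$ is homogeneous.
\end{thm}

For fields of a common characteristic this contains \cite[Theorem 1.1]{MS}. The usual suspension argument gives the following consequence.

\begin{thm}[Discrete case]
Let $\Lambda$ be a cocompact lattice in $\widetilde U$. Every $\iota(\Lambda)$-invariant and $\iota(\Lambda)$-ergodic probability measure $\mu$ on $G/\Gamma$ is homogeneous.
\end{thm}

\begin{proof}
The measure $\int_{\widetilde U/\Lambda}\iota(u)\mu\times\delta_{u\Lambda}\,du$ on $(G\times\widetilde U)/(\Gamma\times\Lambda)$ is ergodic for the diagonal action of $\widetilde U$. By Theorem \ref{t:main} it is homogeneous, with stabilizer $L$, say. Its fibre measures depend continuously on the base point. Hence $L\cap(G\times\Lambda)$ preserves $\mu$ and acts transitively on its support.
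\end{proof}

We now describe the proof. Its outline is that of \cite{MT}: we put a diagonalizable element in the stabilizer, and then compare expansion with contraction. There are three new steps.

First, we shear along finite dimensional groups of polynomial {\em curves} in the stabilizer, and we discard terms of high degree (\S\ref{s:basic}). No algebraicity of the stabilizer is needed for this. The price is that we must stop slightly before a torus displacement becomes visible.

Second, we attach to a generic displacement a grading that is optimal in the spirit of Kempf \cite{K}. For this grading the partial information from \S\ref{s:basic} yields a torus which normalizes the curves in the stabilizer (\S\ref{s:torus}).

Third, the part of the stabilizer expanded by this torus turns out to be algebraic. The Basic Lemma of \cite{MT,MS} therefore applies to it, and a dominance inequality shows that it produces a diagonalizable element (\S\ref{s:diag}).

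The count in \S\ref{s:count} is a finitary form of the entropy argument of \cite[\S9]{MT}. We use two results of \cite{MS} in an essential way: their Proposition 4.1 and their Basic Lemma. Orbit closures, and products of fields of different characteristics, are not treated here.

\section{Notation and preliminary lemmas}

\subsection{Levels}
Put $k=\mathbb F_p((t^{-1}))$, with $|t|=p$ and valuation ring $\mathcal O$. Every $k'_v$ is a finite extension of $k$. By restriction of scalars we may therefore assume that $G=\GL_n(k)$. Put $\g=\mathrm M_n(k)$, $X=G/\Gamma$ and $G_\delta=\{g:|g-1|\le\delta\}$ for $\delta<1$.

The letter $q$ always denotes a power of $p$. A {\em $q$-polynomial} is a polynomial in the coordinates with respect to a basis of $k$ over $k^q$. This defines $q$-closed sets and $q$-closures; for $q=1$ they are the usual Zariski notions. A {\em $q$-group} is a $q$-closed subgroup. We identify it with the smooth $k^q$-group in which it is dense. Its Lie algebra is a $k^q$-subspace of $\g$. Open subgroups of a connected $q$-group are $q$-dense. We say that a split torus $S$ lies in, or normalizes, a $q$-closed set if $S(k^q)$ does.

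We use the theory of Borel and Tits for smooth connected affine groups over $k^q$, as given in \cite[Appendix C]{CGP}. Maximal split tori are rationally conjugate. Two pseudo-parabolic subgroups contain a common maximal split torus. The relative Weyl group is represented by rational points, and it is the Weyl group of the relative root system of the maximal pseudo-reductive quotient. A split unipotent subgroup lies in the unipotent radical of a minimal pseudo-parabolic subgroup.

We also use Greenberg's theorem \cite{Gr}, in the following form. If $Y\ne\emptyset$ is the zero set of $q$-polynomials $P_1,\dots,P_m$, then there are $C,\alpha>0$ such that
\begin{equation}\label{e:loj}
\operatorname{dist}(y,Y)\le C(1+|y|)^C\max_i|P_i(y)|^{\alpha}.
\end{equation}

\begin{lem}[\cite{MS}, Proposition 4.1]\label{l:MS}
Let $\mathbb W$ be a unipotent $k$-group on which $\mathbb G_m$ acts with positive weights. There is $q$, depending only on the weights, such that every $k^\times$-invariant subgroup of $\mathbb W(k)$ is a connected $q$-group.
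\end{lem}

Let $\sigma$ be the action of $t^{-1}$, and fix a compact open subgroup $B\supset\sigma B$ of $\mathbb W(k)$. The {\em modulus} of an invariant subgroup $V$ is $\log[V\cap B:\sigma(V\cap B)]$. It is additive in extensions, it is preserved by Chabauty limits, and it is strictly smaller for a proper invariant subgroup.

\subsection{Gradings}
A {\em grading} $\la$ is a real cocharacter of $G$, that is, a decomposition of $k^n$ indexed by real weights. It gives a decomposition $\g=\bigoplus_w\g_w$. Put
\[
N_\la=1+\g_{>0},\qquad Z_\la=G\cap\g_0,\qquad P_\la=Z_\la N_\la,
\]
and define $N^-_\la$ and $P^-_\la$ in the same way. Let $S_\la$ be the smallest split torus of which $\la$ is a real cocharacter. If a $q$-group $\F$ is normalized by $S_\la$, then its intersection with the big cell $N_\la^-Z_\la N_\la$ is the product of its intersections with the three factors. If $\F$ is connected and unipotent, this product is all of $\F$.

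For a graded $k^q$-subspace $\mathfrak m$ put $\wt_\la(\mathfrak m)=q^{-1}\sum_ww\dim_{k^q}\mathfrak m_w$, and put $\wt_\la(\F)=\wt_\la(\Lie\,\F)$. If $\la$ is integral and $\F\subset N_\la$, this number is proportional to the modulus of $\F$.

\subsection{Curve groups}
A {\em curve} is a polynomial map $f:k\to G$ with $f(0)=1$. We write $f=1+\sum_jf_jx^j$. A {\em curve group} is a group of curves of bounded degree, under pointwise multiplication, which takes values in a unipotent group and is stable under the substitutions $x\mapsto cx$. Put $(\sigma f)(x)=f(x/t)$. By Lemma \ref{l:MS}, a curve group $\bV$ is a connected $q$-group for large $q$. The group $\ev\bV=\{f(1):f\in\bV\}$ contains all values of its members.

A split unipotent group is an affine space as a variety. Hence the group $U$ of Theorem \ref{t:main} is $\ev\bU$ for some curve group $\bU$. From now on $U=\ev\bU$ for an arbitrary curve group $\bU$, $\mu$ is a $U$-invariant and $U$-ergodic probability measure, and $\Sigma$ is its stabilizer. We shall prove that $\mu$ is homogeneous.

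\begin{lem}\label{l:values}
Let $\bN$ be a curve group, $H\subset G$ a closed subgroup, and $\bV=\{f\in\bN:f(k)\subset H\}$. There are $\delta>0$ and a compact set $C\subset\bN$ such that $f\in C\bV$ whenever $f\in\bN$ and $f(\mathcal O)\subset G_\delta H$.
\end{lem}

\begin{proof}
Otherwise there are $f_i$ with $f_i(\mathcal O)\subset G_{\delta_i}H$ and $\delta_i\to0$, which tend to infinity modulo $\bV$. Choose $m_i\to\infty$ so that $\sigma^{m_i}f_i\in\phi_i\bV$ with $\phi_i\in B\setminus(\sigma B)\bV$. A limit of the $\phi_i$ lies outside $\bV$ and has all its values in $H$, which is absurd.
\end{proof}

\subsection{Ergodic measures on algebraic varieties}
Let $\tilde\mu$ be the lift of $\mu$ to $G$.

\begin{lem}[Cf.~\cite{MT}, Proposition 3.2]\label{l:hull}
For each $q$ there are a connected $q$-group $F_q\supset U$ and $g_0\in G$ such that $\mu(F_qg_0\Gamma)=1$, and such that proper $q$-closed subsets of $F_qg_0$ are $\tilde\mu$-null. The group $\Sigma\cap F_q$ is open in $\Sigma$, and $F_q$ contains all curves in $\Sigma$. Moreover, let $\bU'$ be a curve group in $\Sigma$. Then the group $F_q$ attached to almost every $\ev\bU'$-ergodic component of $\mu$ contains the normal closure of $\ev\bU'$ in the group $F_q$ attached to $\mu$.
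\end{lem}

\begin{proof}
Let $Y$ be a minimal $q$-closed set with $\tilde\mu(Y)>0$. It is irreducible. If the images in $X$ of two minimal sets overlap in positive measure, then the two sets differ by a right translation from $\Gamma$. So the sets $hY$, $h\in\Sigma$, form a countable family, and the stabilizer of $Y$ in $\Sigma$ is open. The stabilizer of $Y$ in $G$ is $q$-closed, so it contains all curves in $\Sigma$.

Let $\Delta=\{\gamma\in\Gamma:Y\gamma=Y\}$, and let $E$ be its $q$-closure. Then $\mu$ lifts to $Y/\Delta$ and projects to $G/E$, which we embed in a projective space. Let $f\in\bU$, and let $x\to\infty$ in $k^q$. Unless $[w]$ is fixed by $f(k^q)$, the point $f(x)[w]$ tends to a point that is strictly deeper in the filtration by the powers of the augmentation ideal of $U$. So a finite invariant measure is carried by the fixed points of $U$. By ergodicity and minimality, $Y=g_0E$ for some $g_0$. Put $F_q=g_0Eg_0^{-1}$.

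Each such group $E$ is defined over the countable field generated by the coordinates of $\Gamma$, so there are only countably many. For each of them, the set of $g\in F_qg_0$ with $g^{-1}(\ev\bU')g\subset E$ is $q$-closed. It is therefore null or all of $F_qg_0$. This gives the last claim.
\end{proof}

The groups $F_q$ decrease with $q$, and each is $1$-dense in $F_1$.

\section{Two algebraic statements}

Let $f\neq1$ be a curve in $N_\la$. Its {\em slope} is the largest $\varsigma$ with $f_j\in\g_{\ge\varsigma j}$ for all $j$. Its {\em leading part} is obtained by replacing each $f_j$ with its component in $\g_{\varsigma j}$. The {\em cone} of a curve group in $N_\la$ is the group generated by the leading parts of its members.

\begin{lem}\label{l:cone}
Let $\bW$ be the cone of $\bV$. Let $R\to\infty$, and let $a\in S_\la$ be a sufficiently divisible power which acts on each $\g_w$ by scalars of size $R^{w+o(1)}$. Then, on bounded sets, $a^{-1}\bV a$ and $\bW$ are within $R^{-\alpha}$ of each other, for some $\alpha>0$. The group $\bW$ is a curve group with the same modulus as $\bV$. Both $\bW$ and $\ev\bW$ are $q$-groups normalized by $S_\la$, for large $q$.
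\end{lem}

\begin{proof}
Only finitely many slopes occur. On the subgroup of curves of slope at least $\varsigma$, taking the components of slope $\varsigma$ is a homomorphism. Its image $\bV_\varsigma$ is closed by Lemma \ref{l:MS}, so the homomorphism is open.

On components of slope $\varsigma$, conjugation by $a$ agrees with a substitution $x\mapsto cx$. Let $\Theta_\varsigma$ be conjugation by $a^{-1}$ followed by this substitution. It maps $\bV$ onto $a^{-1}\bV a$. It fixes the components of slope $\varsigma$, and it multiplies those of larger slope by $O(R^{-\alpha})$. So bounded elements of $\bV_\varsigma$ are approximated by $a^{-1}\bV a$. Conversely, take a bounded element of $a^{-1}\bV a$ of slope $\varsigma$. Divide it by the image under $\Theta_\varsigma$ of a bounded lift of its leading part. The result is bounded and has larger slope. By induction, the limit of $a^{-1}\bV a$ is the ordered product $\prod_\varsigma\bV_\varsigma$. The remaining claims follow from Lemma \ref{l:MS}.
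\end{proof}

\begin{lem}\label{l:dom}
Let $\F$ be a connected $q$-group containing $S_\la$, with unipotent radical $\mathcal R$ over $k^q$. Put $\F^+=\langle\F\cap N_\la,\F\cap N_\la^-\rangle$. There is a real cocharacter $\la_1$ of $\F$, commuting with $\la$, with the following properties.
\begin{itemize}
\item[(a)] $\la-\la_1$ is central in $\F/\mathcal R$. For given $\la$, only finitely many $\la_1$ occur up to conjugacy in $G$.
\item[(b)] Every cocharacter of $S_{\la_1}$ has a nonzero multiple which maps $(k^q)^\times$ into $\F^+$.
\item[(c)] Let $\nu$ be a cocharacter of $S_{\la_1}$ with $N_\nu=N_{\la_1}$. Let $W\subset\F$ be a subgroup whose $1$-closure contains $\F\cap N_\la\cap N_\nu$. In any $k$-representation of the $1$-closure of $\F$, and for any $q'$, every $\nu$-graded $W$-invariant $k^{q'}$-subspace $\mathfrak m$ has $\wt_\nu(\mathfrak m)\ge0$. Moreover, $S_\nu$ lies in the $1$-closure of the normal closure of $W$ in $\F$.
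\item[(d)] If $h\in\F\cap N^-_\la$ and $h\notin\mathcal R$, then $\F\cap N_\la$ and the $S_{\la_1}$-conjugates of $h$ do not generate a unipotent group.
\end{itemize}
\end{lem}

\begin{proof}
Choose a maximal split torus containing $S_\la$, with Weyl group $\mathcal W$. Put $\la_1=\la-|\mathcal W|^{-1}\sum_{w\in\mathcal W}w\la$. A $\mathcal W$-invariant cocharacter is orthogonal to all roots of $\F/\mathcal R$. Also, $\mathcal W$ permutes the weights of the torus on $k^n$. This gives (a).

The big cell generates $\F$. So $\F^+$ is normal, and $S_\la(k^q)$ is central in $\F/\F^+$. Hence $a\cdot(wa)^{-1}\in\F^+$ for $a\in S_\la(k^q)$ and $w\in\mathcal W$. This gives (b).

For (c) we follow \cite[Lemma 6.5]{MS}. Let $v$ be a $W$-fixed vector of $\nu$-weight $m$. Pass to a composition factor in which $v$ is nonzero. There $\mathcal R$ acts trivially, so $v$ is fixed by $\F\cap N_\la$. The span of $\F v$ is therefore the span of $(\F\cap P^-_\la)v$, and it has weights at most $m$. By (b), $\nu$ has determinant one on this span. So $m\ge0$.

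Applied to a top exterior power, this proves the inequality for $q'=1$. In general, filter $\mathfrak m\otimes_{k^{q'}}k$ by the powers of the nilradical of $k\otimes_{k^{q'}}k$. The graded pieces are $W$-invariant $k$-subspaces of the representation, and the inequality follows. For the last claim in (c), use a faithful representation of the quotient by the normal closure, together with its dual.

For (d) we may assume that $\mathcal R=1$. If the group in question is unipotent, then it lies in a minimal pseudo-parabolic subgroup. This subgroup shares a maximal split torus with $\F\cap P_\la$ and contains $\F\cap N_\la$. So it contains none of the opposite root groups, and it lies in $P_\la$. Hence $h=1$.
\end{proof}

\section{Polynomial like behavior and the basic lemma}\label{s:basic}

\subsection{Time changes}
Fix a grading $\la$, and drop it from the notation. Use a norm on $k^n$ with an orthonormal eigenbasis for $\la$. Let $D>0$ be such that $\ell(w,j)=w-j/D$ is nonzero for all weights $w$ and all $j\ge1$. For $R\ge1$ and a series $h=\sum h_{w,j}x^j$ with $h_{w,j}\in\g_w$, put
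\[
\|h\|_R=\sup_{w,j}|h_{w,j}|R^{-\ell(w,j)}.
\]
This norm is ultrametric and submultiplicative. It applies to constant matrices as well.

Let $\bN$ (resp.\ $\bB$) be the group of series in $1+x\g[[x]]$ that involve only terms with $\ell>0$ (resp.\ $\ell<0$). Then $\bN$ is a curve group in $N$, and it is normalized by $P$. Solving degree by degree, every $h\in1+x\g[[x]]$ is uniquely a product $b\omega$ with $b\in\bB$ and $\omega\in\bN$. If $\|h-1\|_R\le1$, then $\|b-1\|_R\le1$ and $\|\omega-1\|_R\le1$.

For $g\in G$ and $f\in\bN$ write
\[
g^{-1}fg=\beta_g(f)\,\omega_g(f),\qquad\beta_g(f)\in\bB,\quad\omega_g(f)\in\bN.
\]
Both factors are polynomials in $x$ of bounded degree. They depend polynomially on $f$ and $g^{\pm1}$, and they commute with the substitutions $x\mapsto cx$. For a subgroup $\bV\subset\bN$ put $\bV(R)=\{f\in\bV:\|f-1\|_R\le1\}$. If $\bV$ is closed, these {\em boxes} are compact groups which increase to $\bV$.

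\begin{lem}\label{l:first}
Let $\bW\subset\bN$ be a curve group. For large $q$, the set $E=\{h\in P^-:\omega_h(\bW)\subset\bW\}$ is a $q$-group. Let $f\in\bW$ be such that $f$ and $f^{-1}$ have degree at most $d$, and suppose that $Dw>2d$ for all positive weights $w$. Then for $Y\in\Lie\,E$, the positive part of $\Ad(f(1))Y$ lies in the Lie algebra of the $q$-closure of $\ev\bW$.
\end{lem}

\begin{proof}
The group $P^-$ normalizes $\bB$, so $\omega_{hh'}=\omega_{h'}\circ\omega_h$ for $h,h'\in P^-$. Thus $E$ is a $q$-closed submonoid, and hence a group. The derivative of $h\mapsto\omega_h(f)f^{-1}$ at $h=1$ sends $Y$ to the part of $fYf^{-1}-Y$ with $\ell>0$. By the assumption on $D$, this is the part of $fYf^{-1}$ with $w>0$. Now evaluate at $x=1$.
\end{proof}

\begin{lem}\label{l:shadow}
Let $\bV\subset\bN$ be a curve group with cone $\bW$, let $E$ be as above, and let $C\subset\bN$ be compact. There is $\alpha>0$ with the following property. Let $R\to\infty$, and let $a$ be as in Lemma \ref{l:cone}. If $|g-1|<1$, $\|g-1\|_R<1$ and $\omega_g(\bV(R))\subset C\bV$, then $a^{-1}ga$ is within $R^{-\alpha}$ of $E$.
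\end{lem}

\begin{proof}
Put $(\Theta f)(x)=af(cx)a^{-1}$, where $|c|=R^{-1/D+o(1)}$ is chosen so that $\Theta$ maps $\bN(1)$ into $\bN(R)$. We have $\omega_g\circ\Theta=\Theta\circ\omega_{a^{-1}ga}$, and $\Theta^{-1}C$ is polynomially close to $1$. By Lemma \ref{l:cone}, $\omega_{a^{-1}ga}$ maps $\bW(1)$ polynomially close to $\bW$. Also, $a^{-1}ga$ is polynomially close to $P^-$. Apply \eqref{e:loj}.
\end{proof}

\subsection{The basic lemma}
Call a set $\mathcal S\subset G$ {\em negligible} if for every $\ve>0$ there are $\delta>0$ and a compact set $\Omega$ with $\mu(\Omega)>1-\ve$, such that $g\Omega\cap\Omega=\emptyset$ for all $g\in\mathcal S\cap G_\delta$. A finite union of negligible sets is negligible.

Let $Q\supset U$ be a closed subgroup, and put $\Sigma_Q=\Sigma\cap Q$. Assume that $\bU\subset\bN$, and put
\[
\bV=\{f\in\bN:f(k)\subset\Sigma_Q\}.
\]
Call $y\in X$ {\em generic} if the following holds for every compact open subgroup $\mathbf C\supset\sigma\mathbf C$ of $\bV$: the image of the Haar measure of $\sigma^{-m}\mathbf C$ under $f\mapsto f(1)y$ tends to $\mu$ as $m\to\infty$. By the martingale theorem, almost every point is generic. Conjugation by a constant commutes with $\sigma$. Hence
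\begin{equation}\label{e:cert}
\text{if $h\in P$ normalizes $\bV$, and $y$ and $hy$ are generic, then $h\in\Sigma$.}
\end{equation}

\begin{prop}\label{p:basic}
Let $\eta>0$. For all $g\in Q$ outside a negligible set, and all $R\geq1$ with $\|g-1\|_R<1$, we have
\[
\omega_g(\bV(R))\subset\bN(1)\bV\qquad\text{and}\qquad \ev\bV(R)\cdot g\subset G_\eta\cdot\ev\bV(R).
\]
\end{prop}

\begin{proof}
Fix $m\ge1$ and $\ve>0$. We shall find $\Omega$ and $\delta$, with $\mu(\Omega)>1-\ve$, such that
\begin{equation}\label{e:step}
\omega_g(\bV(R))\subset\bN(1)\bV\quad\Longrightarrow\quad\omega_g(\bV(R))\subset(\sigma^m\bN(1))\bV
\end{equation}
whenever $g\in Q\cap G_\delta$, $g\Omega\cap\Omega\ne\emptyset$ and $\|g-1\|_R<1$.

This is enough. There is $\kappa>1$ with $\sigma\bN(\kappa R)\subset\bN(R)$ for all $R$, and $\omega_g$ commutes with $\sigma$. So \eqref{e:step} gives the first inclusion, by induction starting from $R=1$. The second inclusion follows on taking $m$ large. Indeed, $\beta_g(f)\to1$ as $g\to1$, uniformly in $R$ and in $f\in\bV(R)$. For bounded $R$ this holds by continuity, and for large $R$ it holds because $\|\beta_g(f)-1\|_R\le1$.

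{\em Step 1. The set $\Omega$.} By Lemma \ref{l:MS} and Chevalley's theorem, $\bV$ is the stabilizer of a vector $\mathsf v$ in a $k^q$-representation $\rho$ of $\bN$. Put $\Psi_g(f)=\rho(\omega_g(f))\mathsf v-\mathsf v$. This is a $q$-polynomial map of bounded degree on a unipotent group. So there is $m_0$, independent of $g$, such that any $m_0$ successive left differences kill it. It follows that if $|\Psi_g|\ge\eta_0$ at one point of a compact subgroup, then $|\Psi_g|\geq\eta_0$ on a proportion at least $2^{-m_0}$ of that subgroup.

Let $\{c_j\}_{j\ge1}$ be dense in $k$. Choose compact sets $\Omega_j$ of generic points, with $\mu(\Omega_j)\to1$ rapidly. By Doob's maximal inequality there is a compact set $\Omega$, with $\mu(\Omega)>1-\ve$, such that for all $y\in\Omega$, all $j$ and all $R$, the proportion of $f\in\bV(R)$ with $f(c_j)y\notin\Omega_j$ is less than $2^{-m_0-j-2}$.

{\em Step 2. Matching.} Suppose that \eqref{e:step} fails for $g_i\to1$ and $R_i$, with $y_i,g_iy_i\in\Omega$. Then $R_i\to\infty$. By compactness of $\bN(1)$ there is $\eta_0>0$ such that $|\Psi_{g_i}|\ge\eta_0$ somewhere on $\bV(R_i)$.

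Let $\mathbf I$ be the group $1+x\mathrm M_n(\mathcal O)[[x]]$. It is normalized by $g_i$. For $f\in\bV(R_i)$ we have $g_i^{-1}fg_i\in\mathbf If'$ for some $f'\in\bV(R_i)$. The map $\bV(1)f\mapsto\bV(1)f'$ is a well defined injection of a finite set to itself. So if $f$ is Haar distributed, then $f'$ can be chosen Haar distributed too. Hence there are $f_i,f_i'\in\bV(R_i)$ such that
\[
g_i^{-1}f_ig_i=b_i\phi_if_i',\qquad b_i=\beta_{g_i}(f_i),\quad\phi_i\in\bN(1),\quad|\Psi_{g_i}(f_i)|\ge\eta_0,
\]
and such that $f_i(c_j)g_iy_i$ and $f_i'(c_j)y_i$ lie in $\Omega_j$ for all $j$.

We have $b_i\to1$, and we may assume that $\phi_i\to\phi$. Then $\phi\notin\bV$. The two points above differ by $g_ib_i(c_j)\phi_i(c_j)$, which lies in $Q$. So $\phi(c_j)\in Q$, and $\phi(c_j)$ maps a generic point to a generic point.

{\em Step 3. The limit lies in $\bV$.} Let $h\in\bV$. For large $i$ we have $hf_i\in\bV(R_i)$, so $(g_i^{-1}hg_i)b_i\phi_i\in\mathbf I\bV$. Taking $\bN$-components and passing to the limit gives $h\phi\in\bN(1)\bV$. Thus $c\mapsto\rho(h(c\,\cdot)\phi)\mathsf v$ is a bounded $q$-polynomial, and so it is constant. Therefore $\phi^{-1}\bV\phi\subset\bV$. Since $\bV$ is stable under substitutions, every value $\phi(c)$ normalizes $\bV$. By \eqref{e:cert}, $\phi(c_j)\in\Sigma_Q$ for all $j$. So $\phi\in\bV$, a contradiction.
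\end{proof}

\begin{cor}\label{c:P}
{\rm(a)} All $g\in P\cap Q$ outside a negligible set normalize $\bV$ and lie in $\Sigma$.

{\rm(b)} Consider the ergodic decomposition of $\mu$ under a unipotent subgroup of $\Sigma$. Almost every component $\mu'$ has the following property. Let $\phi$ be a $k^q$-rational map from a connected $q$-group to $P\cap Q$, with $\phi(1)=1$, whose values preserve $\mu'$. Then the values of $\phi$ lie in $\Sigma$ and in $F_{q'}$ for every $q'$.
\end{cor}

\begin{proof}
For small $g\in P$ we have $\|g-1\|_R<1$ for all $R$, and $\omega_g(f)=g^{-1}fg$. So $g^{-1}\bV g\subset\bN(1)\bV$. Applying powers of $\sigma$ shows that $g$ normalizes $\bV$. Now (a) follows from \eqref{e:cert}.

For (b), we may assume that $\mu'$ is carried by generic points, and that it gives positive mass to one of the sets $\Omega$ in (a). Then the values of $\phi$ near $1$ normalize $\bV$ and lie in $\Sigma$, hence also in $F_{q'}$. By density, all values normalize $\bV$ and lie in $F_{q'}$. Apply \eqref{e:cert}.
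\end{proof}

\section{Measures invariant under a diagonalizable element}\label{s:count}

\begin{prop}\label{p:count}
Let $\la$ be a cocharacter such that $\la(t)$ lies in $\Sigma$ and in every $F_q$. Let $U'\subset\Sigma\cap N_\la$ be a $q$-group, for some $q$, which is normalized by $S_\la$. Assume the following.
\begin{itemize}
\item[(i)] For all $q$, every graded $U'$-invariant $k^q$-subspace $\mathfrak m\subset\g$ has $\wt_\la(\mathfrak m)\ge0$.
\item[(ii)] $S_\la$ lies in the $1$-closure of the normal closure of $U'$ in $F_1$.
\end{itemize}
Then $F_q\cap N_\la$ and $F_q\cap N_\la^-$ are contained in $\Sigma$ for all large $q$.
\end{prop}

\begin{proof}
Write $U'=\ev\bU'$, where the curve group $\bU'$ is normalized by $S_\la$. Choose $D$ large for $\bU'$ as in Lemma \ref{l:first}. Let $q$ be large in terms of $\la$ and $D$, and let $s$ be a sufficiently divisible power of $\la(t)$.

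Put $F=F_q$, and let $L$ be the $q$-closure of the normal closure of $U'$ in $F$. The natural map from $F$ to $F_1$ has geometrically unipotent kernel. So (ii) gives $S_\la\subset L$. Since $L$ is closed and normal and contains $s$, it contains $F\cap N$ and $F\cap N^-$.

{\em Step 1. Ergodic components.} Let $\mu'$ be a typical $U'$-ergodic component of $\mu$. By Poincar\'e recurrence, $s^{-r}\mu'\to\mu'$ along a sequence of $r\to\infty$. Let $\bV\subset\bN$ be the group of curves preserving $\mu'$, let $\bW\supset\bU'$ be its cone, and put $W=\ev\bW$. By Lemma \ref{l:cone}, $W$ preserves $\mu'$.

Let $E$ be as in Lemma \ref{l:first}. The span of $\Ad(U')\Lie\,E$ is graded and $U'$-invariant, and its positive part lies in $\Lie\,W$. By (i),
\begin{equation}\label{e:ineq}
\wt_\la(W)\ge-\wt_\la(E\cap N^-).
\end{equation}

{\em Step 2. Counting.} Apply Proposition \ref{p:basic} to $\mu'$, with $Q=G$. We obtain $\delta$ and $\Omega$, with $\mu'(\Omega)>3/4$. Let $X_0$ be compact and open with $\mu'(X_0)>3/4$. Decrease $\delta$ so that $G_\delta$ acts freely at the points of $X_0$. Put
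\[
K_r=s^rG_\delta s^{-r},\qquad B_r=K_0\cap K_r,\qquad W_r=W\cap K_r.
\]
Suppose that $g\in B_r$ and $g\Omega\cap\Omega\neq\emptyset$. By Lemma \ref{l:shadow}, $s^{-r}gs^r$ is within $o(1)$ of $E$ as $r\to\infty$. So for large $r$, each $B_r$-orbit contains at most $I=[E\cap K_0:E\cap B_1]$ orbits of $B_{r+1}$ that meet $\Omega$. Hence only $O(I^r)$ orbits of $B_r$ meet $\Omega$.

For $r$ in our sequence we can therefore find $y_r\in\Omega$ with $s^{-r}y_r\in X_0$ and $\mu'(B_ry_r)\gg I^{-r}$. The sets $wB_ry_r$, for $w\in W_r/W_0$, are disjoint. By \eqref{e:ineq} there are at least $I^r$ of them. So $\mu'(W_rB_ry_r)\gg1$. Apply $s^{-r}$ and pass to the limit. This gives $\mu'(W_0(P^-\cap G_\delta)y)>0$ for some $y$.

By Lemma \ref{l:hull}, the group $F'=F_q$ attached to $\mu'$ contains $W$, lies in the $q$-closure of $WP^-$, and contains $L$. So $F\cap N\subset F'\cap N=W$. Thus $F\cap N$ preserves almost every $\mu'$, and hence it preserves $\mu$.

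{\em Step 3. The opposite group.} We use Margulis' thickening argument. Regard $\mu$ as a measure on $Y=F/(F\cap g_0\Gamma g_0^{-1})$. A right Haar measure of $F$ descends to $Y$, and it is preserved by $L$. Let $M=\langle F\cap N,F\cap N^-\rangle$.

Weak limits of $\psi\circ s^{r}$ and of $\psi\circ s^{-r}$ in $L^2(Y)$ are fixed by $F\cap N^-$ and by $F\cap N$, respectively. Weak convergence to zero under a unitary operator is equivalent to weak convergence to zero under its inverse. So $\psi\circ s^r\to0$ weakly whenever $\psi$ is orthogonal to the $M$-fixed vectors.

Take $\psi=\varphi\circ h-\varphi$, where $h\in M$ and $\varphi$ is locally constant with compact support. For small $\delta$, the function $\psi\circ s^r$ is invariant under $F\cap P^-\cap G_\delta$. Since $\mu$ is invariant under $s$ and $F\cap N$, we get
\[
\mu(\psi)=\int_Y\int_{F\cap G_\delta}\psi(s^rfy)\,df\,d\mu(y).
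\]
The inner integral is bounded, and it tends to $0$ for each $y$. So $\mu(\psi)=0$, and $M\subset\Sigma$.
\end{proof}

\section{Construction of a normalizing torus}\label{s:torus}

In this section and the next, $Q$ is a $q$-group for some $q$, with $U\subset Q\subset F_1$. We prove the following.

\begin{prop}\label{p:key}
Suppose that $Q\setminus\Sigma$ is not negligible. Then there are a nontrivial cocharacter of $Q$ and a group $U'\subset Q$ which satisfy the hypotheses of Proposition \ref{p:count}. Moreover, {\rm(ii)} holds with $Q$ in place of $F_1$.
\end{prop}

Enlarge $\bU$, among the curve groups in $\Sigma_Q$, so that the nilpotent algebra $\mathfrak a$ spanned by $U-1$ has maximal dimension. Let $\bV_\infty$ be the group of all curves in $\Sigma_Q\cap(1+\mathfrak a)$. By maximality,
\begin{equation}\label{e:max}
\text{a curve in $\Sigma_Q$ which generates a unipotent group with $U$ lies in $\bV_\infty$.}
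\end{equation}

\subsection{A generic displacement}
Choose an ultrafilter on $Q\setminus\Sigma$ which contains no negligible set, and pass to ultrapowers. We call the original objects {\em standard}, and we use the same letter for a set and its ultrapower. Let $g$ be the class of the identity map. Then $g$ is infinitesimally close to $1$, and it lies in no standard negligible set. Subtracting leading terms repeatedly, we write
\[
g=1+\sum_{i=1}^le_iY_i,
\]
where the $Y_i\in\g$ are standard and linearly independent, and $e_1$ and the ratios $e_{i+1}/e_i$ are infinitesimal.

Let $\B_j$ be the unital algebra generated by $\mathfrak a$ and $Y_1,\dots,Y_j$. Suppose that $\mathfrak a\subset\Rad\,\B_l$. Then the radical series of $\B_l$ gives a grading with $U\subset N$ and $g\in P$. Corollary \ref{c:P}(a) gives $g\in\Sigma$, which is false. So there is a least $j\ge1$ with $\mathfrak a\not\subset\Rad\,\B_j$. Put $T=|e_j|^{-1}$, and define $\gamma_i\in[0,\infty]$ by $|e_i|=T^{-\gamma_i+o(1)}$.

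Let $\B$ be generated by $1$, $\mathfrak a$ and the $Y_i$ with $\gamma_i<\infty$. Split a composition series of the $\B$-module $k^n$ into {\em blocks}. Let $\la_c$ be a grading whose weight spaces are the blocks, with $\B\subset\g_{\ge0}$. Put $J=N_{\la_c}$, and let $\pi$ be the projection to block diagonal matrices. Then $\pi\mathfrak a\ne0$, and $g$ is within $T^{-A}$ of $P_{\la_c}$ for every standard $A$.

We write $y\approx Y$ if $y$ is within $T^{-\alpha}$ of $Y$ for some standard $\alpha>0$. By \eqref{e:loj}, for $|y|\le T^{o(1)}$ this relation is preserved by finite intersections of $q$-closed sets.

\subsection{An optimal grading}
Let $\Pi$ be the set of standard gradings of the blocks, of trace zero on each block, such that
\[
\pi Y_i\in\g_{\ge-\gamma_i}\ \text{ for all $i$ with $\gamma_i<\infty$},\qquad \pi u_m\in\g_{\ge\ve_0m}\ \text{ for all $u\in\bU$ and $m\geq1$}.
\]
For small $\ve_0>0$ this set is nonempty: use a small multiple of the radical series of $\B_{j-1}$ on each block. The blocks are irreducible, so gaps between consecutive weights on a block are at most the largest finite $\gamma_i$. The conditions are closed and depend only on the filtration. Hence $\Pi$ is compact as a set of weighted flags.

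Let $\bV^{(d)}$ be the curve group of those $f\in\bV_\infty$ with $f_m\in\mathfrak a^{\lceil m/d\rceil}$ for all $m$. Let $m_d(\la,\varsigma)$ be the modulus of the subgroup of $\pi\bV^{(d)}$ consisting of curves of slope at least $\varsigma$. Put
\[
\Phi_d(\la)=\int_0^\infty m_d(\la,\varsigma)\,d\varsigma,\qquad\Phi(\la)=\sum_{d\ge1}\frac{2^{-d}\,\Phi_d(\la)}{1+m_d(\la,0)}.
\]
The denominators do not depend on $\la$. Chabauty limits preserve the modulus, so $\Phi$ is upper semicontinuous on $\Pi$. Fix $\la\in\Pi$ which maximizes $\Phi$. From now on, $N,Z,P,N^-,P^-$ without further subscripts are the groups attached to $\la$ inside the block diagonal group.

\begin{lem}\label{l:tilt}
Let $\A$ be a graded unital algebra of block diagonal matrices. Suppose that it contains the component of $\pi Y_i$ of weight $-\gamma_i$ for each $i$ with $\gamma_i<\infty$, and the coefficients of all leading parts of curves in $\pi\bV_\infty$. Then no nontrivial curve in the cone of any $\pi\bV^{(d)}$ has all its coefficients in $\Rad\,\A$.
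\end{lem}

\begin{proof}
Let $\la'$ be a grading which commutes with $\la$, has trace zero on each block, and splits the radical series of $\A$ on each block. Then $\A$ has nonnegative $\la'$-weights, and $\Rad\,\A$ has $\la'$-weights at least $1$.

Fix $d$ and let $\ve>0$ be small. Passing from $\la$ to $\la+\ve\la'$ does not decrease the slope of any curve in $\pi\bV^{(d)}$. It also preserves the conditions on the $Y_i$. So $\la+\ve\la'\in\Pi$, and each $\Phi_d$ has nonnegative right derivative at $\ve=0$.

If the lemma fails, then some leading part has all its coefficients in $\Rad\,\A$. The slope of the corresponding curve increases at a positive rate, so some $\Phi_d$ has positive right derivative. The difference quotients of $\Phi_d$ are $O(m_d(\la,0))$, uniformly in $d$. By dominated convergence, $\Phi$ has positive right derivative. This contradicts the choice of $\la$.
\end{proof}

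\subsection{Consequences of the basic lemma}
For a large integer $M$ put $\la_*=\la+M\la_c$. The groups $N_*$ and $P_*$ attached to $\la_*$ do not depend on $M$. By \eqref{e:max}, $\bV_\infty$ is the group of all curves in $\Sigma_Q\cap N_*$.

Let $\bV_{D,M}$ be the group $\bV$ of \S\ref{s:basic} for $\la_*$ and $D$. We use only large $D$ outside a countable set. For fixed $D$, the group $\pi\bV_{D,M}$ increases with $M$ inside a fixed curve group, so it is constant for $M\ge M(D)$. Take $M(D)$ increasing in $D$, and put
\[
\bV_D=\bV_{D,M(D)},\qquad V_D=\ev\bV_D.
\]
Let $\bW_D$ be the cone of $\pi\bV_D$, put $W_D=\ev\bW_D$, and let $E_D\subset P^-$ be the group attached to $\bW_D$ in Lemma \ref{l:first}.

Fix $a\in S_\la$ which is an $m$-th power for every standard $m$ and acts on $\g_w$ by scalars of size $T^{w+o(1)}$. Put $\bar y=a^{-1}\pi(y)a$. Then $|\bar g|\le T^{o(1)}$.

Given $M$ and a standard $\ve>0$, put $R=T^{1-\ve}$. Call $y\in Q$ {\em tame} if the following hold:
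\begin{itemize}
\item $y$ is infinitesimally close to $1$, and within $T^{-A}$ of $P_{\la_c}$ for all standard $A$;
\item $\|y-1\|_R<1$, where the norm is taken for $\la_*$;
\item $\ev\bV_{D,M}(R)\cdot y\subset G_\eta\Sigma_Q$ for all standard $D$ and $\eta>0$.
\end{itemize}
By Proposition \ref{p:basic}, $g$ is tame. Moreover, for $f\in\bV_{D,M}(R)$ there is $v\in\ev\bV_{D,M}(R)$ such that $f(1)gv^{-1}$ is infinitesimally close to $1$. This element is tame too, because the boxes are groups and increase with $D$.

\begin{lem}\label{l:tame}
Fix $D$, and let $M$ be large in terms of $D$. There is $\alpha>0$ such that, for all small $\ve$ and all tame $y$:
\begin{itemize}
\item[(a)] $\bar y$ is within $T^{-\alpha}$ of $E_D$;
\item[(b)] $y$ is within $T^{-\alpha}$ of the normalizer of $\bV_D$ in $Q\cap P_*$.
\end{itemize}
Moreover, $g$ is within $T^{-A}$ of the normalizer of the group of curves in $\bV_D$ with values in $J$, for every standard $A$.
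\end{lem}

\begin{proof}
For $f\in\bV_{D,M}(R)$, the values of $\omega_y(f)$ on $\mathcal O$ lie in $G_\eta\Sigma_Q$. By Lemma \ref{l:values}, $\omega_y(f)\in C\bV_{D,M}$ for a standard compact set $C$. For large $M$, the box $\bV_{D,M}(R)$ projects onto the corresponding box of $\pi\bV_D$. So we may project by $\pi$ and apply Lemma \ref{l:shadow}. Passing from $R$ to $T$ costs a factor $T^{O(\ve)}$. This gives (a).

Write $y=n^-z$, with $n^-\in N^-_{\la_*}$ and $z\in P_*$. Then $n^-$ is polynomially close to $1$, with a fixed exponent. So there is $\alpha'>0$ such that $z^{-1}f(c)z\in G_\eta\Sigma_Q$ for all $f\in\bV_D(1)$ and $|c|\le T^{\alpha'}$. Apply Lemma \ref{l:values} to the rescaled curve, and scale back. We find that $z^{-1}fz$ is within $O(T^{-\alpha'})$ of $\bV_D$. Now (b) follows from \eqref{e:loj}.

The last claim is proved in the same way. A curve in $J$ can be rescaled by any fixed power of $T$ and still lie in a box, provided that $M$ is large enough.
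\end{proof}

\subsection{An algebraic group attached to $g$}
Fix $D$, and let $q$ be large in terms of $D$ and $\la$. We define four objects.
\begin{itemize}
\item $W$ is the $q$-closure of $\bigcup_{D'}W_{D'}$.
\item $\mathcal V$ is the $q$-closure of the group generated by all curves in $\Sigma_Q\cap J$.
\item $\F$ is the smallest $q$-group of block diagonal matrices which contains $S_\la$ and $W$ and satisfies $\bar g\approx\F$. It is connected, because an $S_\la$-conjugate of a point near $\bar g$ is infinitesimally close to $1$.
\item $\mathcal N$ is the $q$-group of those elements of $Q\cap P_*$ which normalize $\bV_D$ and $\mathcal V$, and whose image under the Levi projection $\theta:P_*\to Z$ lies in $\F$.
\end{itemize}
Let $\A$ be the algebra spanned by $\F$, and let $\pi':\A\to\A/\Rad\,\A$ be the projection. The scalars $e_i$ have distinct orders of magnitude, and $\bar g\approx\A$. So $\A$ contains the components of the $\pi Y_i$ required in Lemma \ref{l:tilt}. Therefore
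\begin{equation}\label{e:norad}
\text{$\pi'$ is injective on every $\bW_{D'}$.}
\end{equation}

\begin{lem}\label{l:F}
We have $\F\cap N=W$, and $\F\cap N^-\subset E_{D'}$ for $D'\le D$. Moreover, $\F^+\cap Z$ lies in the $q$-closure $\mathcal Z$ of $\theta(\mathcal N)$.
\end{lem}

\begin{proof}
Let $E\subset P^-$ be a $q$-group normalized by $S_\la$. Let $\F(E)$ be the stabilizer of the $q$-closure of $EW$ under right translations. It consists of those $h$ for which $Wh$ lies in that closure. It is normalized by $S_\la$, it meets $N$ in $W$, and it meets $P^-$ inside $E$. If $\bar g\approx\F(E)$, then $\F$ lies in the closure of $\F(E)S_\la$. In that case $\F\cap N$ and $\F\cap N^-$ lie in $\F(E)$. So it suffices to prove that $\bar g\approx\F(E)$ for $E=P^-$, for $E=E_{D'}$ and for $E=N^-\mathcal Z$.

Let $f$ be a curve in one of the cones, and let $h\in E_{D''}$ with $D''$ large. Modulo a power of $x$ which tends to infinity with $D''$, the curve $f(x)h$ is the product of a series in $P^-$ and a curve in $W$. So a given $q$-polynomial that vanishes on $P^-W$ vanishes on $f(x)h$ for $x\in k^q$, once $D''$ is large enough. Finitely many $f$ and finitely many polynomials define $\F(P^-)$. Hence $E_{D''}\subset\F(P^-)$ for large $D''$, and Lemma \ref{l:tame}(a) gives $\bar g\approx\F(P^-)$.

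Now fix $f$ as before. By Lemma \ref{l:cone}, $f$ is polynomially close to $a^{-1}\pi(\tilde f)a$ for some $\tilde f$ of polynomial size in a fixed $\bV_{D''}$. Take $M$ large, and let $|c|\le T^{-C\ve}$ for a suitable constant $C$. Then $\tilde f(cx)$ lies in a box $\bV_{D''',M}(R)$, where $D'''$ depends on $\ve$. So the $P^-$-component of $f(c)\bar g$ is polynomially close to $\bar y$, for a tame element $y=\tilde f(c)gv^{-1}$.

That component is also polynomially close to $\F$, and the $N$-component of $f(c)\bar g$ is polynomially close to $W$. By Lemma \ref{l:tame}, $\bar y$ is close to $E_{D'}$ and $y$ is close to $\mathcal N$. For the latter we use that $\mathcal V$ is the closure of the values of curves of bounded degree. All the exponents here are independent of $\ve$.

Let $E$ be $E_{D'}$ or $N^-\mathcal Z$, and take a $q$-polynomial vanishing on $EW$. We have shown that its value at $f(c)\bar g$ is at most $T^{-\alpha}$ for $|c|\le T^{-C\ve}$, with $\alpha$ independent of $\ve$. This value is a $q$-polynomial in $c$ of fixed degree. So its coefficients are at most $T^{-\alpha+O(\ve)}$. Taking $\ve$ small gives $\bar g\approx\F(E)$.
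\end{proof}

\subsection{The torus}
Apply Lemma \ref{l:dom} to $\F$, and let $\la_1$ be the resulting cocharacter. By Lemma \ref{l:F}, $S_{\la_1}\subset\mathcal Z\subset\F\cap Z$. The image of $S_{\la_1}$ in $\F/\mathcal R$ is centralized by $\mathcal Z$. The kernel of $\theta$ is unipotent, so a maximal torus of $\mathcal N$ maps isomorphically onto a maximal torus of $\mathcal Z$.

It follows that, after conjugating $\la_1$ by $\mathcal R\cap Z$, it lifts to a real cocharacter of $\mathcal N$. The lift is conjugate to $\la_1$ under $N_*$. We conjugate $\mu$, $Q$ and $g$ accordingly. This does not change the cones, and it changes $\bar g$ only by a polynomially small amount. So we may assume that
\[
S_{\la_1}\subset\mathcal N.
\]
Put $N_1=N_{\la_1}$, and define $Z_1,P_1,N_1^-,P_1^-$ in the same way, in $G$. Fix a cocharacter $\nu$ of $S_{\la_1}$ with $N_\nu=N_1$, and write $\wt=\wt_\nu$. By Lemma \ref{l:dom}(a), only finitely many $\nu$ are needed. So, by Lemma \ref{l:MS}, we may assume that $q$ was chosen large enough for all the $\nu$-invariant subgroups of $N_1^{\pm}$ used below to be $q$-closed.

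For $D'\le D$, decompose $\bV_{D'}=\bV_{D'}^-\bV_{D'}^0\bV_{D'}^+$ according to the sign of the $\nu$-weights. On $\pi'\F$ the gradings $\la$ and $\la_1$ act in the same way. So the leading part of a curve in $\pi(\bV_{D'}^-\bV^0_{D'})$ is killed by $\pi'$. By \eqref{e:norad},
\begin{equation}\label{e:neg}
\bV_{D'}^-\text{ and }\bV_{D'}^0\text{ take values in }J.
\end{equation}
Every $v\in\ev\bV_{D'}^+$ lies on the curve
\begin{equation}\label{e:orbit}
x\mapsto\nu(x^q)v\nu(x^q)^{-1},
\end{equation}
which takes values in $\ev\bV_{D'}^+$. Together with \eqref{e:neg}, this shows that $V_{D}\cap J$ is generated by values of curves in $\Sigma_Q\cap J$. This last statement does not involve $\nu$, so it holds for every $D$.

\subsection{The expanded part has bounded degree}
Choose $D_1$ so that $W_{D_1}$ is $1$-dense in $\bigcup_{D'}W_{D'}$. Let $d$ bound the degrees in $\bV_{D_1}$. Choose $D_0\ge D_1$ with $D_0w>2d$ for all positive weights $w$ of $\la$ and of $\la_*$. Assume that $D\ge D_0$.

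\begin{lem}\label{l:base}
We have $\pi V_D=\pi V_{D_0}$ and $W=W_{D_0}$, and $\pi'$ is injective on $W$. Moreover, $\pi V_{D_0}\subset P_{\la-\la_1}$, and its Levi projection is a bijection onto $W$.
\end{lem}

\begin{proof}
Let $\F'$ be the $q$-closure of $\pi'\F$. The curves \eqref{e:orbit}, for $v\in\pi V_D$, form a curve group isomorphic to $\pi V_D$. Its cone has the same modulus and consists of curves of the same form. By \eqref{e:norad} this cone embeds in $\F'\cap N$. So $\wt(\pi V_D)\le\wt(\F'\cap N)$. By Lemma \ref{l:dom}(b), $\wt(\F'\cap N)=-\wt(\F'\cap N^-)$.

By Lemma \ref{l:F}, the time changes by $\F'\cap N^-$ preserve $\pi'\bW_{D_0}$. Consider the span of $\Ad(\pi'W_{D_1})\Lie(\F'\cap N^-)$. By Lemma \ref{l:first} its positive part lies in $\Lie(\pi'W_{D_0})$, and by Lemma \ref{l:dom}(c) its weight is nonnegative. Therefore
\[
\wt(\pi V_D)\le\wt(\pi'W_{D_0})\le\wt(W_{D_0})\le\wt(\pi V_{D_0})\le\wt(\pi V_D).
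\]
Here the third inequality holds because $W_{D_0}$ lies in the limit of the groups $a^{-1}(\pi V_{D_0})a$. So all these numbers are equal. Hence $\pi V_D=\pi V_{D_0}$, the limit just mentioned is $W_{D_0}$, and $W_D=W_{D_0}$. Also $\pi'$ is injective on $W_{D_0}$. The equalities $\pi V_D=\pi V_{D_0}$ and $W_D=W_{D_0}$ do not involve $\nu$, so they hold for all $D\geq D_0$. Thus $W=W_{D_0}$.

Since $\la-\la_1$ centralizes $\pi'W$, it centralizes $W$. Since $\la_1$ normalizes $\pi V_{D_0}$, the group $W$ is also the limit of $\pi V_{D_0}$ under $\la-\la_1$. Suppose that some $v\in\pi V_{D_0}$ lies outside $P_{\la-\la_1}$, or is a nontrivial element of $N_{\la-\la_1}$. Rescaling $v$ by $\nu$, we get a nontrivial limit point in $N^-_{\la-\la_1}$ or in $N_{\la-\la_1}$. This is impossible, and the last claim follows.
\end{proof}

From now on $D=D_0$. Fix $M$ large. Put $V^\pm=\ev\bV_{D_0}^\pm$ and $\xi=\la_*-\la_1$. For a $k^q$-subspace $\mathfrak m\subset\g$, let $\mathfrak m^\infty$ be its limit under $\la_*$ in the Grassmannian. For large $M$ this limit does not depend on $M$.

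\begin{lem}\label{l:summary}
\begin{itemize}
\item[(a)] Every $\nu$-graded $k^q$-subspace of $\g$ which is invariant under $\ev\bV_{D_1}^+$ has nonnegative weight.
\item[(b)] $V^+\subset P_\xi$, $V^-\subset N_\xi$, and $\wt(V^+\cap N_\xi)+\wt(V^-)=0$.
\item[(c)] Every curve in $\Sigma_Q\cap P_*\cap N_1$ takes values in $V^+$.
\end{itemize}
\end{lem}

\begin{proof}
If $\mathfrak m$ is as in (a), then $\mathfrak m^\infty$ has the same weight and is invariant under $W_{D_1}$. So (a) follows from Lemma \ref{l:dom}(c).

Let $\mathcal V_0\subset\mathcal V$ be the $q$-closure of the values of the curves in $\bV_{D_0}$ that lie in $J$. Let $\mathfrak v_0\subset\mathfrak v$ be the Lie algebras of $\mathcal V_0$ and $\mathcal V$. Both are invariant under every $V_{D'}$. By the last claim of Lemma \ref{l:tame}, $\bar g$ is polynomially close to the stabilizers of $\mathfrak v_0^\infty$ and $\mathfrak v^\infty$. These stabilizers also contain $S_\la$ and $W$, so they contain $\F$. By Lemma \ref{l:dom}(b),
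\[
\wt(\mathfrak v_0)=\wt(\mathfrak v)=0.
\]
For $u\in\bV_{D_1}$ and $v\in\Sigma_Q\cap J$, the commutator $[u(x),v]$ is a curve in $J$ of degree at most $2d$. So it lies in $\bV_{D_0}$. Hence $V_{D_1}$ acts trivially on $\mathfrak v/\mathfrak v_0$. By (a), all $\nu$-weights on this quotient are nonnegative. Their sum is zero, so they all vanish. Therefore $\mathcal V$ and $\mathcal V_0$ have the same intersections with $N_1$ and with $N_1^-$.

Using \eqref{e:neg} and \eqref{e:orbit}, we get
\[
\mathcal V\cap N_1=V^+\cap J,\qquad\mathcal V\cap N_1^-=V^-.
\]
By Lemma \ref{l:base}, $V^+\subset P_\xi$ and $V^+\cap N_\xi=V^+\cap J$. This proves (b).

A curve $\phi$ as in (c) generates a unipotent group with $U$. By \eqref{e:max} it lies in some $\bV_{D'}$. By Lemma \ref{l:base}, each value of $\phi$ is a product $vv'$ with $v\in V^+$ and $v'\in V_{D'}\cap J\cap N_1$. This last group is contained in $\mathcal V\cap N_1$, and so in $V^+$.
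\end{proof}

We record two more facts about $\F$. First, $\mathcal R$ meets $N$ trivially, by Lemma \ref{l:base}. Since $\la-\la_1$ centralizes $W$ and is central modulo $\mathcal R$, the elements of $\F\cap N_1$ which commute with $\la-\la_1$ lie in $W$. Apply Lemma \ref{l:dom}(c) to the Lie algebra of $\mathcal R\cap Z_{\la-\la_1}$. It has no positive $\nu$-weights, so it has no negative ones. Hence
\begin{equation}\label{e:R}
\mathcal R\cap Z_{\la-\la_1}\cap N_1^-=1.
\end{equation}

Second, let $\bar g_0$ be the sum of the matrix components of $\bar g$ which have $(\la-\la_1)$-weight zero and negative $\la$-weight. Then
\begin{equation}\label{e:crit}
|\bar g_0|=T^{o(1)}.
\end{equation}
Indeed, $\la-\la_1$ acts trivially on $\A/\Rad\,\A$. So if \eqref{e:crit} failed, the minimality of $\F$ would put $\pi'\F$ in nonnegative $\la$-weights. Then $\pi'W$ would be a nontrivial normal unipotent subgroup of a completely reducible group, which is absurd.

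\section{Construction of a diagonalizable element}\label{s:diag}

We keep the notation of \S\ref{s:torus} and finish the proof of Proposition \ref{p:key}.

\subsection{The Basic Lemma of \cite{MS}}
Let $s=\nu(t^q)$ and $V_r=V^+\cap s^rG_\delta s^{-r}$, for a small $\delta$. Choose $s$-invariant regular cross sections $\mathcal C^\pm$ for $V^\pm$ in $N_1^{\pm}$, as in \cite[\S\S5.1 and 6.2]{MS}. Let $\rho$ be a $k^q$-representation of $G$ in which $V^+$ is the stabilizer of a vector $\mathsf q$. Fix a small neighbourhood of $\mathsf q$. For $g$ near $1$, let $b(g)\le\infty$ be the largest $b$ such that $\rho(V_bg)\mathsf q$ lies in this neighbourhood.

We use the following statement; see \cite[\S5.1, Proposition 5.2 and \S5.3]{MS}, and compare \cite[\S7.5]{MT}. There are compact sets $\Omega$, of measure arbitrarily close to $1$, with the following property. Suppose that $g_i\to1$, $y_i\to y$, and $y_i,g_iy_i\in\Omega$. Suppose that $b_i=b(g_i)<\infty$ and that $s^{-b_i}g_is^{b_i}$ converges to some $h'$. Then, along a subsequence, there is a nonconstant rational map
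\[
\phi:V^+\to P_1^-\mathcal C^+,\qquad\phi(u)=\lim_i\,(s^{b_i}us^{-b_i})\,g_i\,u_i^{-1},\qquad\phi(1)=1,
\]
where $u_i\in V^+$ and $s^{-b_i}u_is^{b_i}$ is bounded. The map $u\mapsto\rho(\phi(u))\mathsf q$ is polynomial. The values of $\phi$ normalize $V^+$, and they preserve the $V^+$-ergodic component of $\mu$ at $y$.

The formula shows that $\phi(u)\in P_1$, and that the $Z_1$-component of $\phi(u)$ is that of $uh'$. We choose $\Omega$ so that the components of its points satisfy Corollary \ref{c:P}(b) for $\la_*$.

\subsection{A sequence of displacements}
Fix $\alpha>0$ such that $\bar g$ is within $T^{-\alpha}$ of $\F$. Let $\ve>0$ be standard and very small in terms of $\alpha$, $\la$, $\la_1$ and $M$. We may take $\nu$ proportional to a vector within $\ve$ of $\la_1$, since this does not change $N_1$ or $V^\pm$.

Represent $T$ and $a$ by functions on $Q$. By \eqref{e:crit}, the set of elements of $Q$ which satisfy
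\begin{equation}\label{e:type}
\|g-1\|_T\le T^\ve,\qquad\operatorname{dist}(\bar g,\F)\le T^{-\alpha},\qquad|\bar g_0|\ge T^{-\ve},\qquad T\ge|g-1|^{-1/2}
\end{equation}
belongs to the ultrafilter. Here the norm $\|\cdot\|_T$ is taken for $\la_*$. So this set is not negligible. We now return to standard objects. For any compact set $\Omega'$ of measure close enough to $1$, there are $g_i\to1$ in $Q$ which satisfy \eqref{e:type}, with $T=T_i$, and $g_i\Omega'\cap\Omega'\neq\emptyset$.

We may also arrange that $g_i\in\mathcal C^-P_1$. To see this, use Doob's inequality to choose $\Omega'$ so that, for $y\in\Omega'$ and all small $\eta$, more than half of $(V^-\cap G_\eta)y$ lies in $\Omega$. Take $\eta=|g_i-1|^{1/2}$. For each $v'\in V^-\cap G_\eta$ there is a unique $v\in V^-$ with $vg_iv'^{-1}\in\mathcal C^-P_1$. The map $v'\mapsto v$ is analytic and $C^1$-close to the identity. So it is a measure preserving bijection of $V^-\cap G_\eta$. Hence, for some $v'$, the element $vg_iv'^{-1}$ moves a point of $\Omega$ into $\Omega$. Since $V^-\subset J$, this replacement preserves the first three conditions in \eqref{e:type}. We still have $g_i\to1$ and $T_i\to\infty$.

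Let $r_i$ be the largest integer with $s^{-r_i}g_is^{r_i}\in G_\delta$. Passing to a subsequence,
\[
s^{-r_i}g_is^{r_i}\to h,\qquad h\in\mathcal C^-\cap Q,\quad h\ne1.
\]
Write $s^{r_i}$ as the element of size $T_i^{\tau_i}$ in the direction of $\la_1$, up to an error $O(\ve)$ in the exponents. The third condition in \eqref{e:type} gives $\tau_i\le1+O(\ve)$. We draw two conclusions from this and from the first condition.

First, $h\in P_\xi$, because the components of $g_i$ of negative $\xi$-weight remain polynomially small.

Second, since $V^+\subset P_\xi$, the elements of $V_{r_i+O(1)}$ have norm $\|\cdot\|_{T_i}$ at most $T_i^{O(\ve)}$. So if $b_i\le r_i+O(1)$, then the map $\phi$ takes values in $P_*\cap Q$. In that case Corollary \ref{c:P}(b) gives
\begin{equation}\label{e:phi}
\operatorname{Im}\phi\subset\Sigma_Q\cap P_*\cap\bigcap_{q'}F_{q'}.
\end{equation}

\subsection{The limit $h$ is not degenerate}
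Suppose that $r_i-b_i\to\infty$ along a subsequence. Then $h'=1$, so $\phi$ is a nonconstant regular map into $\mathcal C^+$. Composing it with a suitable curve \eqref{e:orbit} gives a nontrivial curve in $\mathcal C^+\cap\Sigma_Q\cap P_*$. This contradicts Lemma \ref{l:summary}(c).

So $b_i\ge r_i-O(1)$, and $\rho(V_{r_i}g_i)\mathsf q$ is bounded. Conjugating by $s^{-r_i}$, we see that the $N_1$-component of $uh$ lies in $V^+$ for all small $u\in V^+$. Therefore $h$ belongs to the $q$-group
\[
\F_1=\{y\in Q:V^+y\text{ lies in the $q$-closure of }P_1^-V^+\}.
\]
This group contains $S_{\la_1}$ and $V^\pm$, and $\F_1\cap N_1=V^+$.

The group $\mathcal K=\F_1\cap N_\xi$ is normalized by $V^+$ and by $S_{\la_1}$. Its positive part is $V^+\cap N_\xi$, and its negative part contains $V^-$. By Lemma \ref{l:summary}(a) and (b), its negative part equals $V^-$. Since $h\notin V^-$, it follows that the projection $h_0$ of $h$ to $Z_\xi$ is nontrivial.

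By the first condition in \eqref{e:type}, $h_0\neq1$ forces $\tau_i=1+O(\ve)$. Choose $\ve'$ with $\ve\ll\ve'\ll\alpha$. Conjugate $\pi(s^{-r_i}g_is^{r_i})$ by an element of size $T_i^{1-\ve'}$ in the direction of $\la-\la_1$. This makes all components of nonzero $(\la-\la_1)$-weight tend to zero, so the result tends to $h_0$. On the other hand, the result is a conjugate of $\bar g_i$ by an element of $\F$ of size $T_i^{O(\ve')}$. The second condition in \eqref{e:type} therefore gives $h_0\in\F$.

Thus $h_0\in\F\cap N^-$, and $h_0\notin\mathcal R$ by \eqref{e:R}. By Lemma \ref{l:dom}(d), $W$ and the $S_{\la_1}$-conjugates of $h_0$ generate a group which is not unipotent. This group is the projection to $Z_\xi$ of the group generated by $V^+$ and the $S_{\la_1}$-conjugates of $h$. So the latter group is not unipotent either.

\subsection{Conclusion of the proof of Proposition \ref{p:key}}
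Fix a dense $q$-open subset of $V^+$ on which $uh$ lies in the big cell. Let $Z'$ be the abstract group generated by the $Z_1$-components of $uh$, for $u$ in this subset. It normalizes $V^+$. Let $\mathcal G$ be the set of $y\in\F_1$ such that $uy\in N_1^-Z'V^+$ for all $u$ in some dense $q$-open subset of $V^+$.

The group $\F_1$ acts birationally on $V^+$, so $\mathcal G$ is a group. It contains $V^+$, $Z'$ and $h$. It is normalized by $S_{\la_1}(k^q)$, and $\mathcal G\cap Z_1=Z'$. By Lemma \ref{l:MS}, $\mathcal G\cap N_1^-$ is a connected $q'$-group for some $q'\ge q$.

Let $\F_2\subset Q$ be the connected $q'$-group generated by $V^+$, $\mathcal G\cap N_1^-$ and $S_\nu$. A dense set of elements of $\mathcal G$ lie in $(\mathcal G\cap N_1^-)Z'V^+$. Hence
\[
\F_2\cap N_1=V^+,\qquad\F_2\cap N_1^-=\mathcal G\cap N_1^-,\qquad\F_2^+\subset\mathcal G.
\]
Apply Lemma \ref{l:dom} to $\F_2$ and $\nu$. Since $\F_2^+$ is not unipotent, we obtain a nontrivial cocharacter $\nu_2$ of $\F_2$ with $\nu_2(t)\in\mathcal G\cap Z_1=Z'$.

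In particular $Z'\ne1$, for every choice of the open subset. If $b_i-r_i$ were unbounded, the polynomials $u\mapsto\rho(s^{r_i}us^{-r_i}g_i)\mathsf q$ would tend to a constant along a subsequence, and $Z'$ would be trivial. So $b_i-r_i$ is bounded, and we may assume that it is constant. The Basic Lemma now applies, with $h'$ an $s$-conjugate of $h$. Choose the open subset above so that it corresponds to a part of the domain of $\phi$.

By \eqref{e:phi}, there is an element of $\Sigma_Q\cap P_1$ which normalizes $V^+$, lies in every $F_{q''}$, and has $Z_1$-component $\nu_2(t)$. A high $p$-power of this element is diagonalizable. It equals $\nu_3(t)$, where $\nu_3$ is a cocharacter of the normalizer of $V^+$ in $Q\cap P_1$ whose Levi projection is a multiple of $\nu_2$. So $\nu_3$ is conjugate to this multiple by an element of $Q\cap N_1$ which normalizes $V^+$.

Put $U'=V^+\cap N_{\nu_3}$. Apply Lemma \ref{l:dom}(c) to $\F_2$, $\nu_2$ and $V^+\cap N_{\nu_2}$, and conjugate. We find that $\nu_3$ and $U'$ satisfy (i) and (ii) of Proposition \ref{p:count}, with $Q$ in place of $F_1$. This proves Proposition \ref{p:key}.\qed

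\section{Proof of Theorem \ref{t:main}}

Call a cocharacter $\la$ {\em admissible} if $U\subset P_\la$ and if, for all large $q$, it is a cocharacter of $F_q$ with $F_q\cap N_\la\subset\Sigma$ and $F_q\cap N^-_\la\subset\Sigma$. The trivial cocharacter is admissible. Choose an admissible $\la_0$ with the largest possible number of distinct weights on $k^n$. Take $q$ large, and put
\[
F=F_q,\qquad Q=F\cap P_{\la_0},\qquad L^-=F\cap N^-_{\la_0}.
\]

{\em Step 1. The set $Q\setminus\Sigma$ is negligible.}

Suppose not. Propositions \ref{p:key} and \ref{p:count} give a nontrivial cocharacter $\nu$ of $Q$ such that, for all large $q'$, the groups $F_{q'}\cap N_\nu$ and $F_{q'}\cap N_\nu^-$ lie in $\Sigma$, and $\nu$ is a cocharacter of $F_{q'}$. It lies in the $1$-closure of a subgroup of $P_{\la_0}$ generated by unipotent elements. So it has determinant one on each graded piece of the flag of $\la_0$, and it is not scalar on all of these pieces.

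Conjugating $\nu$ by an element of $F_{q'}\cap N_{\la_0}\subset\Sigma$, we may assume that it commutes with $\la_0$. For large $m$, the cocharacter $\la=m\la_0+\nu$ has more weights than $\la_0$. The group $H=\langle F_{q'}\cap N_\la,F_{q'}\cap N^-_\la\rangle$ lies in $\Sigma$. It is generated by curves, so it lies in every $F_{q''}$.

The $q'$-closure of $U$ is a split unipotent group, because it is generated by curves. So it lies in an $F_{q'}$-conjugate of $P_\la$. Since $F_{q'}=H(F_{q'}\cap P_\la)$, it lies in an $H$-conjugate of $P_\la$. The corresponding conjugate of $\la$ is admissible. This contradicts the choice of $\la_0$.

{\em Step 2. Conclusion of the proof.}

By Step 1 there are $\delta>0$ and a compact set $\Omega$, with $\mu(\Omega)>3/4$, such that every $g\in Q\cap G_\delta$ with $g\Omega\cap\Omega\ne\emptyset$ lies in $\Sigma$. Let $\Omega'$ be the set of $y$ such that more than half of $(L^-\cap G_\delta)y$ lies in $\Omega$. Since $\mu$ is $L^-$-invariant, $\mu(\Omega')>0$. By Lemma \ref{l:hull}, some orbit of $F\cap G_\delta$ meets $\Omega'$ in a set of positive measure.

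Let $y$ and $y'$ be two points of this set. Every coset of $L^-\cap G_\delta$ in $F\cap G_\delta$ maps bijectively onto $(Q\cap G_\delta)\backslash(F\cap G_\delta)$, and it carries Haar measure to the invariant measure. So there are $n,n'\in L^-$ such that $ny$ and $n'y'$ lie in $\Omega$ and differ by an element of $Q\cap G_\delta$. Hence $y'\in\Sigma y$.

Thus $\mu(\Sigma y)>0$, and $\mu(\Sigma y)=1$ by ergodicity. An orbit of a closed subgroup which carries a finite invariant measure is closed \cite[Theorem 1.13]{Rag}. So $\mu$ is homogeneous.\qed

\end{document}
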